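\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Dd}{\mathbf{D}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sat}{\mathrm{sat}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rank}{rank}
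\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Torsion in the homology of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the torsion in the integral homology of a smooth complex projective variety of fixed dimension, in all degrees, in terms of its volume~$V$. The logarithm of its order is at most $V^{2+o(1)}$. For a variety in a fixed projective space, defined by equations whose degree and height are polynomial in~$V$, it is $O(V\log^2V)$, which is within a logarithmic factor of the linear growth seen in examples. The main step is an estimate for the discriminant of the vanishing lattice of a Lefschetz pencil. It rests on the superharmonicity of a negative power of the Hodge norm of a flat section.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Betti numbers of an algebraic variety are controlled by the degrees of its equations, because the number of critical points of a suitable Morse function is controlled by B\'ezout's theorem~\cite{milnor}. The same argument bounds the number of generators of the torsion in the homology, but it says nothing about its \emph{order}. That depends on the differentials of the Morse complex, which come from a gradient flow and are not given by an algebraic construction.

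Bounds for the order are needed whenever one must choose a prime $\ell$ for which cohomology modulo~$\ell$ behaves like rational cohomology, as in the algorithms for zeta functions studied by Kweon and Venkatesh~\cite{kv}. The question also has a Riemannian counterpart. Bader, Gelander and Sauer~\cite{bgs} proved that, in pinched negative curvature and dimension other than~$3$, the logarithm of the order of the torsion is at most linear in the volume. One may ask what remains of this for negative K\"ahler--Einstein metrics.

In this paper, we estimate the quantity
\[
\tau(X)=\sum_{i}\log|\rmH_i(X,\Zz)_{\tors}|
\]
for a smooth connected complex projective variety $X$ of dimension~$n$. Given a very ample line bundle $L$ on $X$, we call
\[
\vol(X,L)=(K_X+(n+2)L)^n
\]
the \emph{volume} of $(X,L)$. It is an integer which bounds both the degree of $X$ and the number of singular members of a Lefschetz pencil in~$|L|$. Our first result holds without any further assumption.

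\begin{theo}\label{th-volume}
Let $V=\vol(X,L)$. Then
\[
\tau(X)\ll V^2(\log 2V)^{n+5},
\]
where the implied constant depends only on~$n$.
\end{theo}

We deduce it from a bound that is nearly linear in~$V$, and in which the size of the coefficients of the equations enters only through a double logarithm.

\begin{theo}\label{th-height}
Suppose that $X\subset\Pp^N$ is cut out, as a scheme, by forms of degree at most~$d$ with algebraic coefficients, and that the vector of all these coefficients has logarithmic height at most~$h$. Let $V=\vol(X,\OO(1))$. Then
\[
\tau(X)\ll V\,(\log 2V)\,\bigl(N\log(2Nd)+\log(2+h)\bigr),
\]
where the implied constant depends only on~$n$.
\end{theo}

Here are two consequences, proved in Section~\ref{sec-applications}. In the first, $d^N$ is also the order of magnitude of the total Betti number of a smooth hypersurface of degree~$d$ in~$\Pp^N$.

\begin{cor}\label{cor-equations}
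Let $X\subset\Pp^N$ be smooth, connected, and cut out as a scheme by forms of degree at most $d\geq2$. Then $\tau(X)\ll d^{2N}(\log d)^{N+5}$. If the coefficients are integers with at most $h\geq 1$ digits, then
\[
\tau(X)\ll d^N\log d\,\log(dh).
\]
The implied constants depend only on~$N$.
\end{cor}

\begin{cor}\label{cor-ke}
If $K_X$ is ample and $v=K_X^n$, then $\tau(X)\ll v^2(\log 2v)^{n+5}$, where the implied constant depends only on~$n$.
\end{cor}

\begin{remark}
There are canonically polarized varieties of every dimension $n\geq 2$ for which $\tau(X)$ grows linearly in the volume (Example~\ref{ex-linear}). We expect that a linear upper bound holds in general, but we do not prove it. We obtain the exponent $1+o(1)$ only when $N\log(2Nd)+\log(2+h)$ is $V^{o(1)}$, and the exponent $2+o(1)$ for all varieties.
\end{remark}

We now compare with earlier work and describe the method. The torsion of $\rmH_1$ is dual to that of the N\'eron--Severi group. It was bounded by Kweon~\cite{kweon}, who counted components of schemes of divisors, and recently by Gu~\cite{gu}, who used a Lefschetz fibration on a surface. Our concern is with higher degrees, where no such algebraic interpretation is available. There, Kweon and Venkatesh~\cite{kv} used cylindrical algebraic decomposition to bound the order of each torsion group by $2^{d^{2^{3N^2}}}$, also for singular varieties. They predicted that a bound doubly exponential in~$N$ should hold. Corollary~\ref{cor-equations} confirms this for smooth varieties.

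We do not triangulate~$X$. By Lefschetz's theory, the torsion that does not come from a hyperplane section is controlled by the lattice of vanishing cycles. We measure these cycles with the Hodge norm, and obtain the following estimate.

\begin{theo}\label{th-pencil}
Let $n\geq 2$. Consider a Lefschetz pencil of hyperplane sections of $X$ whose singular members are indexed by a set $S\subset\Cc\subset\Pp^1$ of cardinality $\mu\geq2$. Set
\[
\lambda(S)=2+\log\frac{\max|u-u'|}{\min|u-u'|},
\]
where $u\neq u'$ run over $S$. Then the vanishing lattice $\Lambda$ satisfies
\[
\log|\disc\Lambda|\ll(\rank\Lambda)\,\log\mu\,\log\lambda(S),
\]
where the implied constant depends only on~$n$.
\end{theo}

The use of the Schwarz lemma for period maps to bound monodromy is familiar from Deligne's finiteness theorem~\cite{deligne}. By itself it is too weak here, because a path to a critical value may have to pass among all the others and be very long in the hyperbolic metric. Two observations remove this loss.
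\begin{enumerate}
\item A negative power of the Hodge norm of a flat section is superharmonic. Hence the critical values around which a given section has no monodromy can be ignored, however many they are.
\item To bound a determinant, we need not reach every critical value. It is enough to find, for each non-zero subspace, \emph{one} short vanishing cycle that is not orthogonal to it. Such a cycle can be located by a binary search in $\log_2\mu$ steps.
\end{enumerate}
To pass from Theorem~\ref{th-height} to Theorem~\ref{th-volume}, we describe $X$ by $V^{1+o(1)}$ parameters. For this we adapt Couveignes's construction of small models of number fields~\cite{couveignes}.

\subsection*{Outline of the paper}
Section~\ref{sec-hodge} contains the estimates for Hodge norms, with constants independent of the rank. In Section~\ref{sec-cycles}, we construct short vanishing cycles and prove Theorem~\ref{th-pencil}. Theorem~\ref{th-height} is proved in Section~\ref{sec-height} and Theorem~\ref{th-volume} in Section~\ref{sec-models}. Section~\ref{sec-applications} gives the corollaries, an integral form of the hard Lefschetz theorem, and an example.

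\subsection*{Notation and conventions}

\subsubsection*{Discs}
We write $D(z,r)$ and $\overline D(z,r)$ for the open and closed discs with centre $z$ and radius~$r$ in~$\Cc$, and $\Dd=D(0,1)$. The hyperbolic metric of $\Dd$ is $2|d\zeta|/(1-|\zeta|^2)$. The symbols $\partial$ and $\bar\partial$ denote the derivatives with respect to $\zeta$ and $\bar\zeta$.

\subsubsection*{Lefschetz pencils}
We use the following classical facts (see~\cite{lamotke} and~\cite[Ch.\,2 and~3]{voisin}). A line in the dual projective space that meets the dual variety $X^\vee$ only transversally at smooth points defines a Lefschetz pencil $(Y_t)$. Let $m=n-1\geq 1$, and let $Y$ be a smooth member. The map $\rmH_i(Y,\Zz)\to\rmH_i(X,\Zz)$ is bijective for $i<m$. For $i=m$ it is surjective, and its kernel is generated by $\mu$ vanishing cycles, one for each singular member. The \emph{vanishing lattice} $\Lambda$ is the image of this kernel in $\rmH_m(Y,\Zz)/\tors$. It is stable under monodromy. We write $\disc\Lambda$ for the determinant of the intersection form $\langle\cdot,\cdot\rangle$ on it.

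The spaces $\Lambda\otimes\Rr$ form a variation of Hodge structure of weight $m$ on $\Pp^1-S$, polarized by the intersection form up to sign. In particular $\disc\Lambda\neq0$. A simple loop around a point of $S$ acts by $v\mapsto v\pm\langle v,\delta\rangle\delta$, where $\delta$ is the corresponding vanishing cycle. It follows that this variation has no non-zero global flat section, and that $\Lambda=0$ if $\mu\leq1$.

The jet bundle $J^1L$ is globally generated, with determinant $K_X+(n+1)L$, and $\mu=c_n(J^1L)$. By the inequality $c_n\leq c_1^n$ for nef bundles~\cite[Cor.\,2.6]{dps} and by adjunction, we have
\begin{equation}\label{eq-class}
\rank\Lambda\leq\mu\leq\vol(X,L),\qquad\vol(Y,L|_Y)\leq\vol(X,L).
\end{equation}

\subsubsection*{Heights}
The height of $(a_1,\dots,a_k)\in\overline\Qq{}^k$ is the absolute logarithmic Weil height of $(1:a_1:\dots:a_k)$. Consider any number of polynomials in $k$ variables, of degree at most $D\geq2$. B\'ezout's inequality~\cite{heintz} says that the degrees of the irreducible components of their zero set add up to at most $D^k$. We also use this consequence of the arithmetic B\'ezout inequality~\cite[\S2.2]{kps}: if the vector of all the coefficients has height at most $h$, then every isolated zero has height at most $D^{O(k)}(1+h)$.

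\subsubsection*{Asymptotic notation}
The implied constants in $\ll$ and $O(\cdot)$ depend only on $n$ (or, equivalently, on $m$), unless stated otherwise.

\section{Hodge norms of flat sections}\label{sec-hodge}

In this section, $\HH$ is a polarized variation of real Hodge structure of weight $m\geq1$ on a Riemann surface, with Hodge types $(p,m-p)$ for $0\leq p\leq m$. We prove three estimates for its flat sections. It is essential that they do not depend on the rank.

Let $(\cdot,\cdot)$ be the Hodge inner product and $\|\cdot\|$ the Hodge norm. The polarization $\langle\cdot,\cdot\rangle$ identifies each fibre isometrically with its dual. Let $E=\bigoplus E^p$ be the sum of the Hodge bundles and $\nabla$ its Chern connection. In a local coordinate $\zeta$, the flat connection is
\[
\nabla+A\,d\zeta+A^*\,d\bar\zeta,
\]
where $A$ is a holomorphic endomorphism of $E$ that maps $E^p$ to $E^{p-1}$. By Griffiths's curvature formula~\cite[Lem.\,7.18]{schmid}, a holomorphic section $s$ of $E^p$ satisfies
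\begin{equation}\label{eq-curvature}
\partial\bar\partial\log\|s\|^2=\|A^*s\|^2-\|As\|^2
\end{equation}
at any point where $\|s\|=1$ and $\nabla s=0$. The dual bundle has the opposite curvature. A flat section $v$ satisfies $\nabla v=-Av\,d\zeta-A^*v\,d\bar\zeta$, and therefore
\begin{equation}\label{eq-flat}
\partial\|v\|^2=-2(Av,v),\qquad
\partial\bar\partial\|v\|^2=2\|Av\|^2+2\|A^*v\|^2.
\end{equation}

The first estimate is a known form of the Schwarz lemma. See~\cite{ss} for estimates of this kind and~\cite[\S4]{hlz} for a sharp version. We include the short proof.

\begin{lem}\label{lm-schwarz}
On a hyperbolic Riemann surface, parallel transport along a path of hyperbolic length $l$ multiplies Hodge norms by at most $e^{ml}$.
\end{lem}

\begin{proof}
Passing to the universal cover and shrinking it slightly, we may assume that $\HH$ is defined near the closure of $\Dd$. Put $\rho=(1-|\zeta|^2)^{-2}$, so that $\partial\bar\partial\log\rho=2\rho$. Let $a_p$ be the operator norm of $A\colon E^p\to E^{p-1}$ and let $q_p=p(m+1-p)$. Both vanish for $p=0$ and $p=m+1$.

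Let $\kappa$ be the maximum of $a_p^2/(q_p\rho)$ over $1\leq p\leq m$ and over $\Dd$. Suppose that $\kappa>0$ and that it is attained at $(p,\zeta_0)$. Choose unit vectors $s_0$ and $s_1$ at $\zeta_0$ with $As_0=a_ps_1$ and $A^*s_1=a_ps_0$. Extend $s_0$ and the linear form $(\cdot,s_1)$ to holomorphic sections $s$ and $\varphi$ whose covariant derivatives vanish at $\zeta_0$. The function $|\varphi(As)|^2\|s\|^{-2}\|\varphi\|^{-2}$ is at most $a_p^2$, with equality at $\zeta_0$. Its quotient by $\rho$ therefore has a local maximum there, and~\eqref{eq-curvature} gives
\[
0\geq2a_p^2-a_{p-1}^2-a_{p+1}^2-2\rho\geq\kappa\rho\,(2q_p-q_{p-1}-q_{p+1})-2\rho=2\rho(\kappa-1).
\]
Thus $\kappa\leq1$ and $\|A\|\leq m/(1-|\zeta|^2)$. We conclude since $|d\log\|v\||\leq2\|A\|\,|d\zeta|$ by~\eqref{eq-flat}.
\end{proof}

It is classical that $\log\|v\|$ is subharmonic for a flat section $v$. We need the following stronger property.

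\begin{lem}\label{lm-super}
If $v$ is a non-zero flat section, then $\|v\|^{-2/m^2}$ is superharmonic.
\end{lem}

\begin{proof}
Fix a point, normalize $v$ so that $\|v\|=1$ there, and put
\[
\alpha=(Av,v),\qquad x=Av-\alpha v,\qquad y=A^*v-\bar\alpha v.
\]
The vectors $x$ and $y$ are orthogonal to $v$. Let $G$ be the self-adjoint operator acting on $E^p$ by $p-m/2$. It has norm at most $m/2$, and $A=AG-GA$. Since $(Gv,v)$ is real, we get
\[
\alpha=(Gv,A^*v)-(Av,Gv)=(Gv,y)-(x,Gv).
\]
Hence $|\alpha|^2\leq\frac12m^2(\|x\|^2+\|y\|^2)$. By~\eqref{eq-flat}, the function $f=\|v\|^2$ satisfies
\[
f\,\partial\bar\partial f=4|\alpha|^2+2\|x\|^2+2\|y\|^2\geq(1+m^{-2})\,|\partial f|^2
\]
at the chosen point. This is the inequality $\partial\bar\partial f^{-1/m^2}\leq0$.
\end{proof}

\begin{lem}\label{lm-harnack}
Let $\Sigma$ be a closed discrete subset of $D(0,R)$ that does not meet $D(0,\varepsilon)$, where $0<\varepsilon\leq R$. Let $\HH$ be defined on $D(0,R)-\Sigma$, and let $v$ be a single-valued flat section. Then
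\[
\|v\|_b\ll\Bigl(1+\frac{\log(2R/\varepsilon)}{\log(R/|b|)}\Bigr)^{m^2/2}\|v\|_0
\]
for every non-zero $b\in D(0,R)-\Sigma$.
\end{lem}

\begin{proof}
We may assume $v\neq 0$. The function $w=\|v\|^{-2/m^2}$ is positive and superharmonic, so it extends to a superharmonic function on $D(0,R)$, possibly infinite on~$\Sigma$. Lemma~\ref{lm-schwarz}, applied on $D(0,\varepsilon)$, gives $w\geq cw(0)$ on $\overline D(0,\varepsilon/2)$ for some $c>0$ depending only on $m$. For $\varepsilon/2\leq|b|<R$, the minimum principle then gives
\[
w(b)\geq c\,w(0)\,\frac{\log(R/|b|)}{\log(2R/\varepsilon)}.\qedhere
\]
\end{proof}

\section{Short vanishing cycles}\label{sec-cycles}

The goal of this section is to prove Theorem~\ref{th-pencil}. Let $\HH$ be the variation on $\Cc-S$ with fibres $\Lambda\otimes\Rr$, and write $\lambda=\lambda(S)\geq2$. After rescaling the coordinate, we may assume that the minimal distance between points of $S$ is~$1$. The diameter of $S$ is then $e^{\lambda-2}$. We fix a base point $t_0$ at distance $1/2$ from $S$. A \emph{vanishing cycle at $t_0$} is the result of transporting a vanishing cycle to $t_0$ along any path in $\Cc-S$. It belongs to~$\Lambda$.

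\begin{prop}\label{pr-short}
For every non-zero subspace $U\subset\HH_{t_0}$, there is a vanishing cycle $\delta$ at $t_0$ such that $\langle\cdot,\delta\rangle$ is not identically zero on $U$ and
\[
|\langle v,\delta\rangle|\leq\lambda^{O(\log\mu)}\|v\|_{t_0}\qquad\text{for all }v\in U.
\]
\end{prop}

We first explain why this suffices.

\begin{proof}[Proof of Theorem~\ref{th-pencil}]
Let $r=\rank\Lambda$. Choose $\delta_1,\dots,\delta_r$ successively, obtaining $\delta_j$ by applying the proposition to
\[
U_j=\{v\in\HH_{t_0}\mid\langle v,\delta_i\rangle=0\text{ for all }i<j\}.
\]
These cycles are linearly independent. By duality, the Hodge distance from $\delta_j$ to the span of $\delta_1,\dots,\delta_{j-1}$ is the norm of the linear form $\langle\cdot,\delta_j\rangle$ on $U_j$. The parallelepiped spanned by the $\delta_j$ thus has volume at most $\lambda^{O(r\log\mu)}$. In an orthonormal basis, the matrix of the polarization is orthogonal. Hence the square of this volume is $|\det\langle\delta_i,\delta_j\rangle|$, which is a non-zero multiple of $\disc\Lambda$.
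\end{proof}

To prove the proposition, we will move $U$ into smaller and smaller discs on which it has non-trivial monodromy.

\begin{defi}
Let $D$ be a disc and $t\in D-S$. A subspace $U\subset\HH_t$ \emph{extends to $D$} if each of its elements is the value at $t$ of a single-valued flat section on $D-S$. We use the same terminology for pullbacks of $\HH$.

A \emph{position} is a triple $(t,r,U)$, where $t$ is at distance at least $\eta=10^{-5}$ from $S$, where $0<r\leq e^\lambda$, and where $U\subset\HH_t$ is a subspace that does not extend to $D(t,r)$. Its \emph{size} is the cardinality of $S\cap D(t,10r)$, which is at least~$1$.
\end{defi}

\begin{lem}\label{lm-halving}
Let $(t,r,U)$ be a position of size $k\geq2$. There are a position $(t',r',U')$ of size at most $k/2$ and a path from $t$ to $t'$ in $\Cc-S$, along which parallel transport maps $U$ onto $U'$ and multiplies the norms of elements of $U$ by at most $\lambda^{O(1)}$.
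\end{lem}

\begin{proof}
Put $S'=S\cap D(t,10r)$. Since $k\geq2$, we have $r\geq1/20$.

\textbf{Step 1.} We choose a centre. For $x\in\Cc$, let $s(x)$ be the smallest radius for which $\overline D(x,s(x))$ contains more than $k/2$ points of $S'$. Then $s(x)\geq1/2$. The function $s$ is continuous and proper, so it attains its minimum at some point $z_0$. Any two of these discs meet, and therefore $|x-z_0|\leq s(x)+s(z_0)\leq2s(x)$.

Choose $z$ with $|z-z_0|\leq1/2$ at distance at least $1/4$ from $S$. Then $|x-z|\leq3s(x)$ for all $x$, so that
\begin{equation}\label{eq-light}
|S'\cap D(x,|x-z|/3)|\leq k/2\qquad\text{for all }x\in\Cc.
\end{equation}
For $u\in S$, set $r_u=\min(|u-z|,r)/40$. Note that $r_u\geq1/800$.

\textbf{Step 2.} We construct a non-constant holomorphic map $\pi\colon\Dd\to D(t,6r)$ with $\pi(0)=t$ such that, for some absolute constant $c>0$:
\begin{itemize}
\item[(a)] the subspace $U$ of $(\pi^*\HH)_0$ does not extend to $\Dd$;
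\item[(b)] if $\pi(\xi)=u\in S$ and $|\zeta-\xi|\leq c\lambda^{-2}$, then $|\pi(\zeta)-u|<r_u/6$.
\end{itemize}

If $|z-t|>2r$, take $\pi(\zeta)=t+r\zeta$. Then (a) holds by assumption, and (b) holds because $r_u=r/40$ for $u\in D(t,r)$.

Suppose that $|z-t|\leq2r$. Let $M=\lceil\lambda\rceil$ and $\pi_0(\zeta)=z+4r\zeta^M$. The image of $\Dd$ is $D(z,4r)$, which lies between $D(t,r)$ and $D(t,6r)$. Choose $a$ with $\pi_0(a)=t$. Then $|a|^M\leq1/2$, so $1-|a|\geq1/(2M)$. An automorphism $g$ of $\Dd$ with $g(0)=a$ is therefore $4M$-Lipschitz. We take $\pi=\pi_0\circ g$.

Since $z\notin S$, a single-valued flat section of $\pi_0^*\HH$ is, near $0$, the pullback of a flat section of $\HH$. It is thus invariant under multiplication by $M$-th roots of unity, and descends to $D(z,4r)-S$. This proves (a).

If $\pi_0(\xi)=u\in S$, then $|\xi|^M=|u-z|/(4r)\geq e^{-\lambda}/16$, and hence $|\xi|\geq1/(4e)$. Moreover, we have $|u-z|\leq160\,r_u$ and
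\[
|\pi_0(\zeta)-u|=|u-z|\,\bigl|(\zeta/\xi)^M-1\bigr|.
\]
This is less than $r_u/6$ as soon as $M|\zeta-\xi|$ is smaller than a suitable absolute constant. Composing with $g$ gives (b).

\textbf{Step 3.} We find the new position. Let $\Sigma=\pi^{-1}(S)$, and let $R$ be the largest radius such that $U$ extends to $D(0,R)$. By (a), we have $0<R<1$. From now on we view the elements of $U$ as flat sections on $D(0,R)-\Sigma$. By maximality, there is a point $\xi\in\Sigma$ with $|\xi|=R$ such that one of these sections has no single-valued continuation to a punctured neighbourhood of $\xi$. Put $u=\pi(\xi)$.

We claim that the segment $[0,\xi]$ contains a point $b$ such that $\pi(b)$ is at distance at least $\eta$ from $S$, such that $\pi([b,\xi])\subset\overline D(u,r_u/3)$, and such that either $b=0$ or $|\pi(b)-u|\geq r_u/6$. If $\pi([0,\xi])\subset\overline D(u,r_u/3)$, take $b=0$. Otherwise, follow the segment backwards from $\xi$ until its image first reaches the circle of radius $r_u/3$ around $u$. The last part of this image crosses the annulus $r_u/6\leq|x-u|\leq r_u/3$. That part is connected and has diameter at least $r_u/6>2\eta$, so it is not covered by the disjoint discs $D(u',\eta)$ for $u'\in S$. This proves the claim.

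Set $t'=\pi(b)$ and $r'=r_u$, and let $U'\subset\HH_{t'}$ be the space of values of our sections at $b$. It is the transport of $U$ along the image of a path from $0$ to $b$ in $D(0,R)-\Sigma$.

Suppose that $U'$ extends to $D(t',r')$. This disc contains $\overline D(u,r_u/3)$, so it contains the image of a convex open neighbourhood $\Omega$ of $[b,\xi]$. By pullback we obtain flat sections on $\Omega-\Sigma$. They agree with the given ones at $b$, and hence on the connected set $(\Omega\cap D(0,R))-\Sigma$. This contradicts the choice of $\xi$. Thus $(t',r',U')$ is a position. Its size is at most $k/2$ by~\eqref{eq-light}, because
\[
D(t',10r')\subset D(u,11r_u)\subset D(u,|u-z|/3)\cap D(t,10r).
\]

\textbf{Step 4.} We estimate the norms. There is nothing to prove if $b=0$. Otherwise (b) gives
\[
\log(R/|b|)\geq R-|b|=|\xi-b|\geq c\lambda^{-2}.
\]
The classical Schwarz lemma gives $|\pi(\zeta)-t|\leq6r|\zeta|$. Hence $\Sigma$ does not meet $D(0,\varepsilon)$ for $\varepsilon=\eta e^{-\lambda}/6$, and $\log(2R/\varepsilon)\ll\lambda$. By Lemma~\ref{lm-harnack}, every $v\in U$ satisfies $\|v\|_b\ll\lambda^{3m^2/2}\|v\|_0$. Since $\lambda\geq 2$, this is the required bound.
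\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-short}]
The disc $D(t_0,e^\lambda)$ contains $S$, and $\HH$ has no non-zero global flat section. Hence $(t_0,e^\lambda,U)$ is a position of size $\mu$. After at most $\log_2\mu$ applications of Lemma~\ref{lm-halving}, we reach a position $(t,r,U')$ of size~$1$. We also get a path $\gamma$ from $t_0$ to $t$ whose transport $v\mapsto v'$ maps $U$ onto $U'$, with $\|v'\|_t\leq\lambda^{O(\log\mu)}\|v\|_{t_0}$ for $v\in U$.

Let $u$ be the only point of $S$ in $D(t,10r)$. It lies in $D(t,r)$. The circle with centre $u$ through $t$ has length at most $2\pi/\log9$ in the hyperbolic metric of $D(u,9r)-\{u\}$. By Lemma~\ref{lm-schwarz}, its monodromy $T$ has operator norm $O(1)$ on $\HH_t$. On the other hand, $T-1=\pm\langle\cdot,\delta'\rangle\delta'$ for a vanishing cycle $\delta'\in\HH_t$, and this operator has norm $\|\delta'\|_t^2$. Therefore $\|\delta'\|_t\ll1$.

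Since $U'$ does not extend to $D(t,r)$, it is not fixed pointwise by $T$, so $\langle\cdot,\delta'\rangle$ is non-zero on $U'$. Let $\delta$ be the transport of $\delta'$ back along $\gamma$. Then $|\langle v,\delta\rangle|=|\langle v',\delta'\rangle|\ll\|v'\|_t$ for all $v\in U$, and the result follows.
\end{proof}

\section{Torsion and heights}\label{sec-height}

In this section, we prove Theorem~\ref{th-height}. We begin by relating torsion to the vanishing lattice.

\begin{lem}\label{lm-induction}
Let $n\geq2$, and let $Y$ be a smooth member of a Lefschetz pencil on $X$ with vanishing lattice $\Lambda$. Then
\[
\tau(X)\leq2\tau(Y)+\log|\disc\Lambda|.
\]
\end{lem}

\begin{proof}
By Poincar\'e duality, $\rmH_i(X,\Zz)$ and $\rmH_{2n-1-i}(X,\Zz)$ have isomorphic torsion subgroups. Hence $\tau(X)$ is twice the contribution of the degrees $i\leq m=n-1$. For $i<m$, the homology of $X$ is that of $Y$. Let $\Lambda^{\sat}$ be the saturation of $\Lambda$ in $\rmH_m(Y,\Zz)/\tors$. The quotient of $\rmH_m(X,\Zz)_{\tors}$ by the image of $\rmH_m(Y,\Zz)_{\tors}$ is $\Lambda^{\sat}/\Lambda$. We conclude using
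\begin{equation}\label{eq-disc}
\disc\Lambda=[\Lambda^{\sat}:\Lambda]^2\disc\Lambda^{\sat}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-height}]
We argue by induction on $n$, the case $n\leq1$ being trivial. Write $B=(2Nd)^N$.

We first choose a pencil with small coefficients. The conormal variety of $X$ is defined by the equations of $X$ and by Jacobian minors, all of degree at most $Nd+1$. By B\'ezout's inequality, $X^\vee$ has degree at most $B^{O(1)}$. Hence there is a non-zero polynomial of degree at most $B^{O(1)}$ in a pair of linear forms $(l_0,l_1)$, whose non-vanishing ensures that the hyperplanes $l_1=tl_0$ form a Lefschetz pencil with smooth member $Y=X\cap\{l_0=0\}$. Indeed, if $X^\vee$ is a hypersurface, one uses the leading coefficient and the discriminant of its equation restricted to the line. Otherwise, one uses the resultant of two coprime forms vanishing on $X^\vee$ in place of the discriminant. We may therefore take $l_0$ and $l_1$ with integer coefficients of absolute value at most $B^{O(1)}$.

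Let $S$ be the set of critical values of this pencil. If $u\in S$ and $x$ is the singular point of $Y_u$, then $(x,u)$ is an isolated solution, in an affine chart, of a system in $N+1$ variables. The system consists of the equations of $X$, the equation $l_1(x)=ul_0(x)$, and the minors which express tangency. It has degree at most $Nd+1$ and height at most $B^{O(1)}(1+h)$. By the arithmetic B\'ezout inequality, $u$ has height at most $B^{O(1)}(1+h)$.

For a non-zero algebraic number $\alpha$, the average of $\bigl|\log|\sigma\alpha|\bigr|$ over $\sigma\in\mathrm{Gal}(\overline\Qq/\Qq)$ is at most twice the height of $\alpha$. As $|S|\leq B^{O(1)}$, some $\sigma$ satisfies
\[
\sum_{u\neq u'}\bigl|\log|\sigma u-\sigma u'|\bigr|\leq B^{O(1)}(1+h).
\]
By the comparison with $\ell$-adic \'etale cohomology, conjugation by $\sigma$ changes neither $\tau(X)$ nor $\tau(Y)$. It also preserves $V$ and $h$. We may thus assume that $\sigma$ is the identity. Then either $\Lambda=0$, or $\log\lambda(S)\ll\log B+\log(2+h)$. In both cases, Theorem~\ref{th-pencil} and~\eqref{eq-class} give
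\begin{equation}\label{eq-discbound}
\log|\disc\Lambda|\ll V(\log2V)\bigl(\log B+\log(2+h)\bigr).
\end{equation}

Finally, $Y\subset\Pp^N$ has volume at most $V$, and it is cut out by forms of degree at most $d$ and height at most $h+O(\log B)$. The theorem follows from the induction hypothesis and Lemma~\ref{lm-induction}.
\end{proof}

\section{Deformation to a variety of small height}\label{sec-models}

The aim of this section is to prove the following statement. We fix $(X,L)$ of dimension $n\geq2$ and volume $V$.

\begin{prop}\label{pr-deform}
The variety $X$ is diffeomorphic to a smooth variety $X'\subset\Pp^N$, with $N\ll\log2V$ and $\vol(X',\OO(1))\ll V$, which is cut out as a scheme by forms of degree $d\ll V$ with algebraic coefficients of height at most $h$, where
\[
\log(2+h)\ll V(\log2V)^{n+4}.
\]
\end{prop}

Theorem~\ref{th-volume} follows at once, by applying Theorem~\ref{th-height} to $X'$.

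Heights obtained from B\'ezout's inequality are exponential in the number of variables, so we need a description of $X$ with few parameters. As in~\cite{couveignes}, we use about $\log V$ coordinates, and we only look for equations that cut out $X$ near its generic point.

\begin{lem}\label{lm-model}
There is an embedding $X\subset\Pp^N$, with $N=n+c\ll\log2V$ and with degree and volume $O(V)$, which has the following property. Let $u_1,\dots,u_n,y_1,\dots,y_c$ be the affine coordinates. There is a space $\mathscr Q$ of polynomials of degree $O(\log2V)$, which has a basis with coefficients in $\{0,\pm1\}$ and satisfies
\[
\dim\mathscr Q\ll V(\log2V)^{n+1},
\]
and there are $F_1,\dots,F_c\in\mathscr Q$ that vanish on $X\cap\Aa^N$ and for which $J=\det(\partial F_i/\partial y_j)$ is non-zero at some point of $X\cap \Aa^N$.
\end{lem}

\begin{proof}
The line bundle $H=K_X+(n+2)L$ is very ample, $H-K_X$ is ample, and $H^n=V$. General sections $s_0,\dots,s_n$ of $H$ define a finite map $X\to\Pp^n$ of degree $V$, and the fibre $Z=\{s_1=\dots=s_n=0\}$ is reduced. By the Koszul complex and Kodaira vanishing, every section of $(n+1)H$ on $Z$ extends to $X$.

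Put $c=2n+2+\lceil\log_2V\rceil$. Let $\mathscr P\subset\Cc[y_1,\dots,y_c]$ be the span of the polynomials $y^\alpha$ and $y^\alpha(y_j^2-y_j)$, for $\alpha\in\{0,1\}^c$ and $1\leq j\leq c$. The map that sends an element of $\mathscr P$ to its values and first derivatives at the points of $\{0,1\}^c$ is block triangular with invertible diagonal blocks. Hence it is bijective, and
\[
P=\dim\mathscr P=(c+1)2^c\ll V\log2V.
\]

Choose general sections $s'_1,\dots,s'_c$ of $(n+1)H$. They already embed $X$, so
\[
(s_0^{n+1}:s_0^ns_1:\dots:s_0^ns_n:s'_1:\dots:s'_c)
\]
is an embedding, with affine coordinates $u_i=s_i/s_0$ and $y_j=s'_j/s_0^{n+1}$. Its degree and volume are $O(V)$, since $H-K_X$ is ample. For special sections $s'_j$, the map $y$ sends $Z$ injectively to $\{0,1\}^c$. For general ones, the elements of $\mathscr P$ therefore take arbitrary values and first derivatives at the $V$ points of $y(Z)$. By semicontinuity, the $\Cc(u)$-linear map
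\[
\Cc(u)\otimes\mathscr P\longrightarrow\Cc(X)^{1+c},\qquad
F\longmapsto\Bigl(F,\frac{\partial F}{\partial y_1},\dots,\frac{\partial F}{\partial y_c}\Bigr)\Big|_X
\]
is surjective. Let $\mathscr K$ be the kernel of its first component. Then $\mathscr K$ has dimension $P-V$ over $\Cc(u)$, and the gradient in $y$ maps it onto $\Cc(X)^c$.

Let $a=2n(n+1)(c+2)$ and $\mathscr Q=\Cc[u]_{\leq a}\otimes\mathscr P$. Elements of $\mathscr P$ have degree at most $c+2$. Elements of $\mathscr Q$ thus define sections of $a'H$, where $a'=a(1+1/(2n))$. Induction on hyperplane sections gives
\[
h^0(X,a'H)\leq V\binom{a'+n}{n}<2V\binom{a+n}{n}.
\]
Hence $\mathscr K\cap\mathscr Q$ has complex dimension greater than $(P-2V)\binom{a+n}{n}$. If its span over $\Cc(u)$ has dimension $\rho$, then some projection to $\rho$ of the $P$ coordinates is injective on it, so this complex dimension is at most $\rho\binom{a+n}{n}$. It follows that the span of $\mathscr K\cap\mathscr Q$ has codimension less than $V$ in $\mathscr K$.

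A proper $\Cc(X)$-subspace of $\Cc(X)^c$ has codimension at least $V$ over $\Cc(u)$. So the gradients of the elements of $\mathscr K\cap\mathscr Q$ span $\Cc(X)^c$ over $\Cc(X)$, and we may choose $F_1,\dots,F_c$ among these elements.
\end{proof}

We will also use a standard way of finding points of small height.

\begin{lem}\label{lm-point}
Let $D\geq2$. Let $W_0\subset\Aa^k$ be defined by polynomials of degree at most $D$, with integer coefficients of absolute value at most $e^D$. Let $W$ be an irreducible component of $W_0$, and let $Q$ be a polynomial of degree at most $D$ that does not vanish identically on $W$. Then $W$ has an algebraic point of height at most $D^{O(k)}$ at which $Q\neq0$.
\end{lem}

\begin{proof}
Suppose that $\dim W>0$. By B\'ezout's inequality, there is a polynomial $Q'$ of degree at most $D^k$ that vanishes on the other components but not on $W$. A general linear section of $W$ provides an irreducible curve $\Gamma\subset W$ of degree at most $D^k$ on which $QQ'$ is not identically zero. Some coordinate $z_j$ is non-constant on $\Gamma$. It omits at most $D^k$ values, and $QQ'$ has at most $2D^{2k}$ zeros on $\Gamma$. Hence there is a point of $\Gamma$ at which $QQ'\neq0$ and $z_j$ equals an integer $a\in[0,3D^{2k}]$.

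A component of $W\cap\{z_j=a\}$ through this point has dimension $\dim W-1$. It is a component of $W_0\cap\{z_j=a\}$, and $Q$ does not vanish identically on it. The degrees of the equations are still at most $D$, so we can repeat the argument. After at most $k$ steps we reach an isolated point, to which the arithmetic B\'ezout inequality applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-deform}]
We use the embedding of Lemma~\ref{lm-model}. Let $d\ll V$ be its degree, and let $e_0\ll\log2V$ bound the degrees of the elements of $\mathscr Q$. We denote by $D$ a number of the form $\exp(O(\log^22V))$, which we will enlarge finitely many times. We call a polynomial \emph{small} if it has integer coefficients, degree at most $D$, and coefficients of absolute value at most $e^D$. Recall that a smooth projective variety of degree $d$ is cut out as a scheme by the forms of degree $d$ that vanish on it~\cite[proof of Th.\,1]{mumford}.

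\textbf{Step 1.} We define a parameter space. Consider pairs
\[
w=(F,x)\in\mathscr Q^c\times\Aa^N=\Aa^k,\qquad k\ll V(\log2V)^{n+2}.
\]
If $F(x)=0$ and $J(x)\neq0$, let $X_w\subset\Pp^N$ be the closure of the unique irreducible component of $\{F=0\}$ through $x$. It has dimension $n$ and degree at most $e_0^c$, and it is smooth at $x$. By Lemma~\ref{lm-model}, we have $X=X_{w_0}$ for some such $w_0$.

By Cramer's rule, there are polynomial vector fields $\partial_i=J\,\partial/\partial u_i+\sum_jJ_{ij}\,\partial/\partial y_j$ that annihilate $F$, where the $J_{ij}$ are Jacobian minors up to sign. They form a basis of the tangent bundle of $X_w$ near $x$. A polynomial $g$ of degree at most $d$ that does not vanish on $X_w$ vanishes to order at most $de_0^c$ at $x$ on $X_w$, since this number bounds the degree of its divisor. Therefore $g$ vanishes on $X_w$ if and only if
\[
(\partial_1^{\alpha_1}\cdots\partial_n^{\alpha_n}g)(x)=0\qquad\text{whenever }\alpha_1+\dots+\alpha_n\leq de_0^c.
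\]
These are linear conditions on $g$. Their matrix $M(w)$ has $\binom{N+d}{N}\leq D$ columns. Its entries, and hence its minors, are small polynomials in $w$.

Let $r$ be the rank of $M(w_0)$, and let $\Delta$ be a minor of size $r$ with $\Delta(w_0)\neq0$. Let
\[
W_0=\{w\mid F(x)=0,\ \rank M(w)\leq r\},
\]
and let $W$ be an irreducible component of $W_0$ through $w_0$. For $w\in W$ with $J(x)\Delta(w)\neq0$, Cramer's rule gives a basis $g_1(w),\dots,g_l(w)$ of the forms of degree $d$ that vanish on $X_w$. Their coefficients are small polynomials in $w$. Let $Z_w\subset\Pp^N$ be the scheme that they define. Then $Z_{w_0}=X$.

\textbf{Step 2.} We express smoothness by one inequation. The forms $g_i(w_0)$ and the minors of size $N-n$ of their Jacobian matrix have no common zero in $\Pp^N$, and their degrees are at most $Nd$. By Macaulay's bound~\cite{lazard}, they generate all forms of degree $(N+1)Nd$. The space of these forms has dimension at most $D$. A suitable maximal minor of the multiplication map is thus a polynomial $\Delta'(w)$ of degree at most $D$ with the following properties: $\Delta'(w_0)\neq0$, and if $\Delta'(w)\neq0$, then all Zariski tangent spaces of $Z_w$ have dimension at most $n$. Put $Q(w)=J(x)\Delta(w)\Delta'(w)$.

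\textbf{Step 3.} We show that, for every $w\in W$ with $Q(w)\neq0$, the variety $X_w$ is a smooth deformation of $X$ in $\Pp^N$. Choose a smooth connected curve $T$ and a morphism $T\to W\cap\{Q\neq0\}$ whose image contains $w_0$ and $w$. Let $\mathscr Z\subset\Pp^N\times T$ be the family defined by the $g_i$.

The subscheme $\{F=0,\ J\neq0\}$ of $\Aa^N\times T$ is smooth over $T$ of relative dimension $n$, and $x$ defines a section of it. Let $\mathscr X$ be the closure in $\Pp^N\times T$ of the connected component that contains this section. It is irreducible of dimension $n+1$. It is contained in $\mathscr Z$, because the $g_i$ vanish on it near the section.

By Step~2, near each of its points $\mathscr Z$ lies in a subscheme that is smooth over $T$ of relative dimension $n$, namely one defined by $N-n$ of the $g_i$. Near a point of $\mathscr X$, this smooth subscheme coincides with $\mathscr X$, since both have dimension $n+1$. Thus $\mathscr X\to T$ is smooth and projective. Its fibre over $w_0$ is non-empty, of dimension $n$, and contained in $X$, so it equals $X$. By Ehresmann's theorem, all fibres are connected and diffeomorphic to $X$, with the same degree and volume. The fibre over $w$ contains the germ of $X_w$ at $x$, so it equals $X_w$. In particular, $X_w$ is smooth of degree $d$, and hence $Z_w=X_w$.

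\textbf{Step 4.} By Lemma~\ref{lm-point}, there is an algebraic point $w\in W$ of height at most $D^{O(k)}$ with $Q(w)\neq0$. The coefficients of the $g_i(w)$ then have height at most $D^{O(k)}$ as well. Since $k\log D\ll V(\log2V)^{n+4}$, we may take $X'=X_w$.
\end{proof}

\section{Examples and applications}\label{sec-applications}

\subsection{Degrees of equations and canonical volume}
The two corollaries of the introduction only require a bound for the volume.

\begin{proof}[Proof of Corollary~\ref{cor-equations}]
We may assume that $n<N$. Let $L=\OO(1)$. The conormal bundle of $X$ twisted by $dL$ is globally generated, so its determinant $(N-n)dL-K_X-(N+1)L$ is nef. Since $\deg X\leq d^{N-n}$, we get
\[
\vol(X,L)\leq((N-n)d)^n\deg X\leq N^nd^N.
\]
The result now follows from Theorems~\ref{th-volume} and~\ref{th-height}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ke}]
There is an integer $a$, depending only on $n$, such that $aK_X$ is very ample~\cite{demailly}. We apply Theorem~\ref{th-volume} to $L=aK_X$, whose volume is $((n+2)a+1)^nv$.
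\end{proof}

\subsection{The integral hard Lefschetz theorem}
So far we have used only one of the two factors in~\eqref{eq-disc}. The other one measures the failure of the hard Lefschetz theorem over $\Zz$.

\begin{cor}
Under the assumptions of Theorem~\ref{th-height}, there is an integer $\Theta\geq1$ with
\[
\log\Theta\ll V(\log2V)\bigl(N\log(2Nd)+\log(2+h)\bigr)
\]
such that, for every prime $\ell\nmid\Theta$, the groups $\rmH^i(X,\Zz_\ell)$ are torsion-free and
\[
c_1(\OO(1))^{n-i}\colon\rmH^i(X,\Zz_\ell)\longrightarrow\rmH^{2n-i}(X,\Zz_\ell)
\]
is bijective for all $i\leq n$.
\end{cor}

\begin{proof}
For $i<n$, let $\theta_i(X)$ be the absolute value of the discriminant of the form $\int_X\alpha\beta\,c_1(\OO(1))^{n-i}$ on $\rmH^i(X,\Zz)/\tors$. We take $\Theta=e^{\tau(X)}\prod_i\theta_i(X)$, which is invariant under Galois conjugation. For a curve, $\Theta$ is the degree.

Let $n\geq2$, and keep the notation of Section~\ref{sec-height}. We have $\theta_i(X)=\theta_i(Y)$ for $i<m$. The restriction map identifies $\rmH^m(X,\Zz)/\tors$ with the orthogonal complement of $\Lambda$ in the unimodular lattice $\rmH^m(Y,\Zz)/\tors$. Hence $\theta_m(X)=|\disc\Lambda^{\sat}|$. The bound follows by induction from~\eqref{eq-disc}, \eqref{eq-discbound} and Theorem~\ref{th-height}.
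\end{proof}

\subsection{Linear growth}
The following classical construction shows that no bound for $\tau(X)$ can be sublinear in the volume.

\begin{example}\label{ex-linear}
Let $C$ be a hyperelliptic curve of genus $g\geq2$, and let $C'\to C''$ be an \'etale double cover of a curve of genus~$2$. Let $X$ be the quotient of $C\times C'$ by the product of the two involutions, which acts freely. Then $K_X$ is ample and $K_X^2=8(g-1)$. The projection $X\to C''$ is a fibre bundle with fibre $C$, and each Weierstrass point of $C$ gives a section. Its monodromy acts on $\rmH_1(C,\Zz)$ through $\pm1$, so
\[
\rmH_1(X,\Zz)\simeq\Zz^4\oplus(\Zz/2\Zz)^{2g}.
\]
Taking the product with $n-2$ curves of genus $2$, we obtain canonically polarized varieties of dimension $n$ and arbitrarily large volume that satisfy $\tau(X)\gg K_X^n$.
\end{example}

\end{document}
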